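\documentclass[11pt]{amsart}
\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{Rk}[theo]{Remark}
\newtheorem{Conjecture}[theo]{Conjecture}
\newtheorem{Opro}[theo]{Open Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Nekhoroshev exponents]{Nekhoroshev exponents of nonconvex nearly
integrable Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The actions of an analytic Hamiltonian system
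$$H(\theta,I)=h(I)+f(\theta,I),\qquad \theta\in\T^n,\ I\in\R^n,\quad n\ge3,
\quad |f|\le\eps,$$
are shown to be stable for a time $\exp(\eps^{-a})$ with $a=n^{-C\log n}$, for
an open and dense set of $h$. The exponents known before for generic $h$ are
exponentially small in $n$. We also improve, for every steep $h$ that is not
quasi-convex and every $n\geq3$, the exponent of Guzzo, Chierchia and Benettin.
This disproves their conjecture that it is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the variation of the action variables in the system
\begin{equation}\label{EqHam}
H(\theta,I)=h(I)+f(\theta,I),\qquad (\theta,I)\in\T^n\times B,\quad n\ge3 .
\end{equation}
Here $B\subset\R^n$ is a closed ball. The functions $h$ and $f$ are real
analytic and extend to bounded holomorphic functions on a fixed complex
neighborhood of $\T^n\times B$, on which $|f|\le\eps$. We write
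$\omega=\nabla h$, and we consider orbits starting in a fixed smaller concentric
ball $B_0$.

Nekhoroshev \cite{N77} proved that, under a generic condition on $h$, all such
orbits satisfy
\begin{equation}\label{EqNek}
|I(t)-I(0)|\le C\eps^{b}\qquad\text{for}\qquad |t|\le\exp(c\,\eps^{-a}).
\end{equation}
The exponent $a$ limits the speed of Arnold diffusion, and its dependence on $n$
is the main quantitative question of the theory. Nekhoroshev's condition is the
following, in which $\pi_\La$ is the orthogonal projection to a subspace $\La$.

\begin{defi}\label{DefSteep}
The function $h$ is \emph{steep} with indices
$\alpha_1,\dots,\alpha_{n-1}\ge1$ if $\omega\ne0$ on $B$ and there are
$c,\xi_0>0$ such that for all $I\in B$, all $j$-dimensional subspaces
$\La\perp\omega(I)$ and all $0<\xi\le\xi_0$,
$$\max_{0\le\eta\le\xi}\ \min_{u\in\La,\ |u|=\eta}|\pi_\La\omega(I+u)|
\ge c\,\xi^{\alpha_j}.$$
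It is \emph{quasi-convex} if $\omega\neq0$ and $h''(I)$ is definite on
$\omega(I)^\perp$ for all $I\in B$.
\end{defi}

Guzzo, Chierchia and Benettin \cite{GCB} established \eqref{EqNek} for steep $h$
with
\begin{equation}\label{EqGCB}
a=\frac1{2n\,\alpha_1\cdots\alpha_{n-2}},\qquad b=\frac a{\alpha_{n-1}} .
\end{equation}
Guided by a heuristic argument, they made the following conjecture.

\begin{Conjecture}[\cite{GCB}]\label{Conj}
The stability exponent in \eqref{EqGCB} is optimal.
\end{Conjecture}

For quasi-convex $h$ all indices are $1$, and \eqref{EqGCB} is the classical
value $1/(2n)$. For any other steep $h$, the exponent \eqref{EqGCB} is
exponentially small. Indeed, take $I$ and a unit vector $v\perp\omega(I)$ with
$h''(I)v\cdot v=0$. For each $j\le n-2$ there is a $j$-dimensional $\La\ni v$
orthogonal to both $\omega(I)$ and $h''(I)v$. Then
$\pi_\La\omega(I+\eta v)=O(\eta^2)$. Hence
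\begin{equation}\label{EqTwo}
\alpha_1,\dots,\alpha_{n-2}\ge2,\qquad\text{so that}\qquad a\le2^{-n}
\quad\text{in \eqref{EqGCB}}.
\end{equation}

Our main result says that this exponential loss does not occur for generic $h$.
Let $\cP_D$ be the space of real polynomials of degree at most $D$ on $\R^n$,
and let $j^D_Ih\in\cP_D$ be the Taylor polynomial of $y\mapsto h(I+y)$ at $0$.

\begin{theo}\label{ThmMain}
There is an absolute constant $C_0$ with the following property. For each
$n\ge3$ there exist an integer $D$ and a closed semialgebraic set
$\Sigma\subset\cP_D$ of codimension larger than $n$, such that if
\begin{equation}\label{EqGeneric}
j^D_Ih\notin\Sigma\qquad\text{for all }I\in B,
\end{equation}
then for all sufficiently small $\eps$, every orbit of \eqref{EqHam} with
$I(0)\in B_0$ satisfies
$$|I(t)-I(0)|\le\eps^{a}\quad\text{for}\quad|t|\le\exp(\eps^{-a}),\qquad
a=n^{-C_0\log n}.$$
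Condition \eqref{EqGeneric} is open in $C^D(B)$. For any $h$, it holds for $h+q$
for Lebesgue almost every $q\in\cP_D$.
\end{theo}

The constant $C_0$ given by the proof is large, so Theorem \ref{ThmMain} beats
\eqref{EqGCB} only for large $n$. Our second result gives a smaller gain, but in
every dimension and with no genericity assumption.

\begin{theo}\label{ThmSteep}
If $h$ is steep with indices $\alpha_1,\dots,\alpha_{n-1}$, then for all
sufficiently small $\eps$ the estimate \eqref{EqNek} holds with
$$a=\frac1{n\,(\alpha_1+1)\,\alpha_2\cdots\alpha_{n-2}},\qquad
b=\frac a{\alpha_{n-1}} .$$
\end{theo}

By \eqref{EqTwo}, both exponents are strictly larger than those of
\eqref{EqGCB} unless $h$ is quasi-convex. So Conjecture \ref{Conj} fails for
every steep $h$ that is not quasi-convex. By Theorem \ref{ThmMain}, for generic
such $h$ it fails by a factor that is exponential in $n$.

The quasi-convex case is well understood. The exponents $a=b=1/(2n)$ are due to
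Lochak and Neishtadt \cite{LN} and P\"oschel \cite{P}. At the price of a smaller
$b$, the exponent $a$ was improved by Bounemoura and Marco \cite{BM} and by Zhang
and Zhang \cite{ZZ}. The examples of Zhang \cite{Z} show that in general it
cannot exceed $1/(2(n-2))$.

Without convexity, the genericity of steepness goes back to \cite{N73}; see
\cite{Ba} for a modern treatment. Exponents involving the product of the indices
were obtained in \cite{N77,Ni04,GCB}, and in \cite{BMM} for H\"older
perturbations. Niederman \cite{Ni07} and Bounemoura and Niederman \cite{BN}
worked with prevalent Diophantine conditions instead of steepness, and their
exponents also decay at least exponentially in $n$. To our knowledge, no
subexponential bound was known for generic $h$.

Let us recall where the product comes from. A displacement $r$ inside a resonance
of multiplicity $j$ brings the orbit across all resonances within distance $r$.
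At the next level, one therefore only knows that $\pi_\La\omega$ is of order $r$.
This allows a displacement $r^{1/\alpha_{j+1}}$, and the losses compound.

Our approach has a parallel in the work of Cheng and Xue \cite{CX} on Arnold diffusion.
They arrange the resonances along a diffusion path in a hierarchy with widely
separated scales. The structure found at one level then enters the next level as
a fixed block, which lives on a subsystem of fewer degrees of freedom. They
obtain genericity, as in \cite{CY}, by comparing the dimension of the family of
obstructions with that of a family of perturbations. Here a hierarchy enters in the
opposite direction: we show that every drifting orbit contains one, and we count
what it costs. No theorem of \cite{CX} is needed. The proof has three
ingredients.
\begin{enumerate}
\item A drifting orbit traces a path in action space that moves, on every time
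interval, only along the resonances it meets during that interval.
\item A piece of such a path that is much longer than the resonance width forces
a degeneracy of $h$. A much longer piece must carry this degeneracy along, and so
contains it twice.
\item The two copies either impose nearly independent conditions on $h$, or force
new conditions on its Hessian. In each case the codimension is multiplied by
$5/4$. After $O(\log n)$ levels it exceeds the number of available parameters.
\end{enumerate}
Ingredient (1) is a reformulation of the classical normal form, and the dimension
count is in the spirit of \cite{N73} and of multijet transversality. The
multiplicative growth of the codimension in (2) and (3) is the new point. The
proof of Theorem \ref{ThmSteep} uses the weighting of resonances by covolumes
from \cite{P,GCB}. It adds confinement by energy conservation, an idea familiar
from the convex case \cite{BG}.

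Each level of our hierarchy costs a power of $n$ in the exponent, and we do not
claim that either theorem is sharp. We leave the following question.

\begin{Opro}
Does Theorem \ref{ThmMain} hold with $a=n^{-C}$?
\end{Opro}

Here is the plan.
\begin{enumerate}
\item Section \ref{SOutline} introduces resonant paths and deduces Theorem
\ref{ThmMain} from a technical theorem about them.
\item Section \ref{SNormal} shows that orbits trace resonant paths.
\item Section \ref{SPattern} defines the degeneracies and the set $\Sigma$.
\item Section \ref{SInduction} carries out the induction along the hierarchy. It
is the core of the paper.
\item Section \ref{SSteep} proves Theorem \ref{ThmSteep}.
\item Appendix \ref{AppInterp} contains an interpolation lemma.
\end{enumerate}

\section{Proof of the main theorem}\label{SOutline}

\subsection{Conventions and notations}
We use $|\cdot|$ for the Euclidean norm and $|k|_1$ for the $\ell^1$ norm of
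$k\in\Z^n$. A subspace of $\R^n$ is \emph{$K$-rational} if it is spanned by
integer vectors with $|k|_1\le K$. For $K\geq1$ there are at most $(3K)^{n^2}$ of
them. For a polynomial $\varphi$ on a subspace, $\|\varphi\|$ is its maximum
modulus on the unit ball. A function on a subspace $\La'$ is extended to larger
subspaces by composing with $\pi_{\La'}$.

We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on $n$, $h$ and the
domains. We use the standard facts on the dimension of semialgebraic sets
\cite[\S2.8]{BCR}, including its invariance under closure.

The following integers depend only on $n$. Let $T$ be the least integer with
$(5/4)^T>n^2$, and put
\begin{equation}\label{EqConst}
G=300\,n\,2^T,\qquad A=6\,G^T,\qquad D=A+1,\qquad N=20\,n^3(T+1).
\end{equation}
Since $T=O(\log n)$, we have $\log(AN)=O(\log^2n)$, with absolute constants.

\subsection{Resonant paths}

\begin{defi}\label{DefPath}
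Let $K\ge1$, $\lambda>0$, and let $g$ be a $C^1$ function. A
\emph{$(K,\lambda)$-resonant path for $g$} is a continuous path $\gamma$ in
$\R^n$, together with a subspace $\La(J)$ for each compact time interval $J$,
such that:
\begin{enumerate}
\item[(R1)] $\La(J')\subset\La(J)$ whenever $J'\subset J$;
\item[(R2)] $\La(J)$ is spanned by vectors $k\in\Z^n$ with $|k|_1\le K$, each of
which satisfies $|k\cdot\nabla g(\gamma(t))|\le K\lambda$ at some $t\in J$;
\item[(R3)] $\dist(\gamma(t)-\gamma(t'),\La(J))\le\lambda$ for all $t,t'\in J$.
\end{enumerate}
\end{defi}

A $(K,\lambda)$-resonant path is also $(K,\lambda')$-resonant for every
$\lambda'\ge\lambda$.

Consider an orbit of \eqref{EqHam}. We say that $k\in\Z^n$ is \emph{resonant at
time $t$} if $|k|_1\le K$ and $|k\cdot\omega(I(t))|\le K\lambda$. We let $\La(J)$
be the span of the vectors that are resonant at some time in $J$. Fix a closed
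ball $B_1$ concentric with $B$, with radius strictly between those of $B_0$ and
$B$.

\begin{pro}\label{PropOrbit}
There is $c>0$ such that the following holds for small $\eps$, for $K\ge1/c$ and
for $\lambda=\sqrt\eps/c$. Let $J$ be a compact interval of length at most
$e^{cK}$ on which $I(t)\in B_1$. Then there is a continuous path $I_J$, lying in
an affine subspace parallel to $\La(J)$, such that for all $t,t'\in J$
$$|I(t)-I_J(t)|\le\lambda/2,\qquad |h(I_J(t))-h(I_J(t'))|\lesssim\eps .$$
In particular, $I|_J$ is a $(K,\lambda)$-resonant path for $h$.
\end{pro}

\subsection{Nonexistence of long resonant paths}
The main technical theorem involves no dynamics.

\begin{theo}\label{ThmPath}
There is a closed semialgebraic set $\Sigma\subset\cP_D$ of codimension larger
than $n$ with the following property. If $h$ satisfies \eqref{EqGeneric} and
$\rho>0$ is small enough, then no $(\rho^{-1/N},\rho^{A})$-resonant path for $h$
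in $B$ has diameter at least $\rho$.
\end{theo}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Put $\lambda=\sqrt\eps/c$, $\rho=\lambda^{1/A}$ and $K=\rho^{-1/N}$. Suppose that
$|I(t)-I(0)|$ reaches $\rho$ at some time with $|t|\le e^{cK}$. Up to the first
such time the action stays in $B_1$. By Proposition \ref{PropOrbit} it traces a
$(K,\lambda)$-resonant path, which contradicts Theorem \ref{ThmPath}. For small
$\eps$ and any $a\le1/(3AN)$ we have $\rho\le\eps^a$ and $cK\ge\eps^{-a}$. This
proves the estimate.

Condition \eqref{EqGeneric} is open because $\Sigma$ is closed and $B$ is compact.
The polynomials $q$ for which $h+q$ violates it form the image of
$B\times\Sigma$ under the smooth map $(I,Q)\mapsto(Q-j^D_Ih)(\,\cdot-I)$. Since
$n+\dim\Sigma<\dim\cP_D$, this image has measure zero.
\end{proof}

\section{The normal form along an orbit}\label{SNormal}

We use P\"oschel's normal form lemma, stated without its numerical constants.

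\begin{lem}[Normal Form Lemma of \cite{P}]\label{LmNF}
There is $c\in(0,1)$, depending only on $n$, $h$ and the domains, with the
following property. Let $U\subset B_1$ be any set and let $\La$ be spanned by
integer vectors. Suppose that $|k\cdot\omega(I)|\ge\beta$ for all $I\in U$ and
all $k\in\Z^n\setminus\La$ with $|k|_1\le K$, and that
$$K\ge1/c,\qquad r\le c\min(1,\beta/K),\qquad \eps\le c\beta r/K .$$
Then there is a real analytic symplectic change of coordinates $\Psi$, whose
image contains $\T^n\times U$, which moves the actions by at most $r/4$, and such
that $H\circ\Psi=h+g+f_*$. Here $g$ has only harmonics in $\La$,
$|g|\lesssim\eps$, and $|f_*|+|\partial_\theta f_*|\lesssim\eps e^{-cK}$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{PropOrbit}]
Apply the lemma to $U=I(J)$ and $\La=\La(J)$, with $\beta=K\lambda$ and
$r=c\lambda$. The nonresonance condition holds by the definition of $\La(J)$, and
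$c\beta r/K=\eps$.

Let $I'(t)$ be the action in the new coordinates. Since
$\partial_\theta g\in\La$, the component of $I'$ orthogonal to $\La$ varies by
$O(\eps e^{-cK}|J|)=O(\eps)$ on $J$. By conservation of energy, $h(I')$ varies by
$O(\eps)$. Let $I_J$ be the projection of $I'$ to the affine subspace parallel to
$\La$ through one point of $I'(J)$. Both estimates follow.

Finally, (R1) and (R2) hold by definition, and (R3) follows by applying the first
estimate to each subinterval of $J$.
\end{proof}

\section{Patterns and the exceptional set}\label{SPattern}

\subsection{Patterns}
Let $\La\ne0$ be a subspace of $\R^n$, not necessarily rational. By the
\emph{jet} of a function on $\La$ at a point, we mean its gradient together with
its Hessian. The value of the function is not included. The space of jets is
$\cJ(\La)=\La\times\mathrm{Sym}(\La)$.

\begin{defi}
A \emph{pattern} on $\La$ with $p$ points is a semialgebraic set $Z$ of tuples
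$(x_1,\dots,x_p;\zeta_1,\dots,\zeta_p)$, where the $x_i\in\La$ are distinct and
$\zeta_i\in\cJ(\La)$. It has \emph{excess} $e$ if
$$\dim Z\le p\dim\cJ(\La)-e .$$
A function on $\La$ \emph{realizes $Z$ at} $x_1,\dots,x_p$ if these points and
its jets at them form an element of $Z$.
\end{defi}

Thus $e$ is a lower bound for the number of equations minus the number of
unknown positions.

\subsection{Four constructions}
The first construction has one point.
\begin{enumerate}
\item[(Z0)] The gradient vanishes and the Hessian has corank at least
$\kappa\geq1$. This pattern has excess $\kappa(\kappa+1)/2$.
\end{enumerate}

The other three start from a pattern $Z'$ on a subspace $\La'\subset\La$, with
$p$ points and excess $e$. Let $V$ be the orthogonal complement of $\La'$ in
$\La$, and let $d=\dim V$.

A \emph{copy of $Z'$ at height $w\in V$} consists of points $x_1+w,\dots,x_p+w$,
with $x_i\in\La'$, and of jets in $\cJ(\La)$ at these points, such that the $x_i$
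and the restrictions of the jets to $\La'$ form an element of $Z'$. The copy is
\emph{anchored} if the $V$-component of the gradient at its first point vanishes.

The copies at all heights form a set of dimension at most
$$\dim Z'+d+p\big(\dim\cJ(\La)-\dim\cJ(\La')\big),$$
so they form a pattern of excess $e-d$. Anchoring imposes $d$ linear conditions
on jet coordinates that are otherwise free. Hence the anchored copies form a
pattern of excess $e$. We obtain the following patterns on $\La$.
\begin{enumerate}
\item[(Z1)] Two copies with no common point, the first one anchored. The excess
is $2e-d$.
\item[(Z2)] Two anchored copies with no common point. The excess is $2e$.
\item[(Z3)] One anchored copy satisfying the following condition, for a given
$1\le\kappa\le\dim\La'$. Let $S:\La'\to\La'$ and $M:\La'\to V$ be the blocks of
the Hessian at the first point. We require that $\kappa$ eigenvalues of $S$ be
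strictly smaller in modulus than all the others, and that $M$ be noninjective on
the $\kappa$-dimensional sum $E$ of their eigenspaces. The excess is
$e+d-\kappa+1$.
\end{enumerate}
To verify the last count, note that $E$ is determined by $S$, while $M$ is
unconstrained in an anchored copy. The noninjective linear maps $E\to V$ have
codimension at least $d-\kappa+1$.

\subsection{The hierarchy of patterns}
Put $e_t=(5/4)^t$. A pattern of \emph{level $0$} is a pattern (Z0) with
$\kappa=1$. A pattern of \emph{level $t+1$} is a pattern (Z0), or a pattern (Z1),
(Z2) or (Z3) built from a pattern of level $t$, provided that the excess listed
above, computed with $e=e_t$, is at least $e_{t+1}$.

A pattern of level $t$ has excess $e_t$ and at most $2^t$ points. It is
determined by a chain of at most $t+1$ nested subspaces and by a discrete
\emph{type}, which lists the constructions, the dimensions and the integers
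$\kappa$. For $t\le T$ the number of types is bounded in terms of $n$. For each
type, the pattern depends semialgebraically on the chain.

\begin{defi}
Let $\Sigma_0$ be the set of $Q\in\cP_D$ such that, for some subspace $\La$, the
restriction $Q|_\La$ realizes a pattern of level $T$ on $\La$. Let $\Sigma$ be
the closure of $\Sigma_0$.
\end{defi}

\begin{lem}\label{LmCodim}
The set $\Sigma$ is semialgebraic and has codimension larger than $n$.
\end{lem}

\begin{proof}
Fix a pattern $Z$ of level $T$ on $\La$, with $p\le2^T$ points. For distinct
$x_1,\dots,x_p\in\La$, the linear map that sends $Q\in\cP_D$ to the jets of
$Q|_\La$ at these points is onto, by Lemma \ref{LmInterp}(3). So the pairs
$(Q,x)$ such that $Q|_\La$ realizes $Z$ at $x$ form a set of dimension at most
$$\dim Z+\dim\cP_D-p\dim\cJ(\La)\le\dim\cP_D-e_T .$$
For each type, the chains form a flag manifold, of dimension at most $n(n-1)/2$.
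Therefore $\Sigma_0$ is semialgebraic, and its codimension is at least
$e_T-n(n-1)/2>n$. The same holds for its closure.
\end{proof}

\section{Induction along the hierarchy}\label{SInduction}

In this section $Q\in\cP_D$ ranges over a bounded set, on which the constants may
depend. The number $\rho>0$ is small, and we put
$$\rho_t=\rho^{\,G^{T-t}}\quad(0\le t\le T),\qquad K=\rho^{-1/N},\qquad
\lambda=\rho_0^{5}.$$
We fix a $(K,\lambda)$-resonant path $\gamma$ for $Q$ in the unit ball. By
continuity, if $\gamma(J)$ has diameter at least $r$, then every point of $J$
lies in a subinterval whose image has diameter exactly $r$.

\subsection{Separating two scales}

\begin{lem}\label{LmGap}
Suppose that $\diam\gamma(J)=\rho_t$. Then there are $R\in[\rho_t^3,\rho_t]$ and
an interval $J_*\subset J$ with $\diam\gamma(J_*)=R$ such that, with
$\mu=R^{1/n}$ and $\La=\La(J_*)$,
\begin{equation}\label{EqGap}
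\La\ne0,\qquad\lambda\le R\mu,\qquad
|\pi_\La\nabla Q|\le R\mu^{9/10}\quad\text{on }\gamma(J_*).
\end{equation}
\end{lem}

\begin{proof}
Let $R_i=\rho_t^{(1+1/n)^i}$ and $J_0=J$. Suppose that $J_i$ has been chosen,
with image of diameter $R_i$. If it contains an interval whose image has diameter
$R_{i+1}$ and whose subspace is strictly smaller than $\La(J_i)$, call that
interval $J_{i+1}$. The process stops at some $i\le n$. Put $J_*=J_i$ and
$R=R_i$. Then $R\ge\rho_t^3$ and $R\mu=R_{i+1}\ge\rho_t^4\ge\lambda$. Since
$R>\lambda$, (R3) gives $\La\ne0$.

Each $s\in J_*$ lies in a subinterval whose image has diameter $R\mu$. The
subspace of that subinterval is $\La$, because the process has stopped. By (R2),
$\La$ has a basis of integer vectors $k_l$ with $|k_l|\le K$ and
$|k_l\cdot\nabla Q(\gamma(s))|\lesssim KR\mu$. Their Gram determinant is at least
$1$, so each vector of the dual basis of $\La$ has norm at most $K^{n-1}$. Hence
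$|\pi_\La\nabla Q(\gamma(s))|\lesssim K^nR\mu$. Finally, by the choice of $N$,
\begin{equation}\label{EqK}
K^n\le K^{n^2(T+1)}=\rho^{-1/(20n)}\le\mu^{-1/20}.
\end{equation}
This gives \eqref{EqGap} for small $\rho$.
\end{proof}

\subsection{Long pieces of the path carry patterns}
For a point $z$ and a subspace $\La$, define
$$Q_{z,\La}(y)=Q(z-\pi_\La z+y),\qquad y\in\La .$$
This is the restriction of $Q$ to $z+\La$, in coordinates in which $z$
corresponds to $\pi_\La z$.

\begin{pro}\label{PropInduction}
Let $0\le t\le T$ and $\diam\gamma(J)=\rho_t$. Then there exist
\begin{enumerate}
\item a pattern $Z$ of level $t$ on a subspace $\La\subset\La(J)$, whose chain
consists of $K$-rational subspaces,
\item a point $z\in\gamma(J)$, and
\item a polynomial $\varphi$ on $\La$ of degree at most $D$, with
$\|\varphi\|\le\rho_t^{1/(10n)}$,
\end{enumerate}
such that $Q_{z,\La}+\varphi$ realizes $Z$ at points within $2\rho_t$ of
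$\pi_\La z$.
\end{pro}

\begin{proof}
We argue by induction on $t$. At each level we apply Lemma \ref{LmGap} to $J$,
obtaining $J_*$, $R$, $\mu$ and $\La$. We then construct $\varphi$ with
$\|\varphi\|\lesssim\mu^{1/5}$. This suffices, since $\mu^{1/10}=R^{1/(10n)}$ and
$R\le\diam\gamma(J)$.

Given two points $z_1,z_2\in\gamma(J_*)$, we write
$$g=Q_{z_1,\La},\qquad a_i=\pi_\La z_i,\qquad \ell=|a_2-a_1|\le R.$$
By (R3), the components of $z_1$ and $z_2$ orthogonal to $\La$ differ by at most
$\lambda$. So \eqref{EqGap} and Taylor's formula give
\begin{equation}\label{EqGrad}
|\nabla g(a_i)|\lesssim R\mu^{9/10},\qquad
|g''(a_1)(a_2-a_1)|\lesssim R\mu^{9/10}+\ell^2 .
\end{equation}

\smallskip
\emph{Level $0$.} Choose $z_1,z_2$ at distance $R$. Then $\ell\ge R/2$. By
\eqref{EqGrad}, $g''(a_1)$ has an eigenvalue of size $O(\mu^{9/10})$. Adding a
quadratic polynomial of norm $O(\mu^{9/10})$, we make the gradient at $a_1$ zero
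and the Hessian at $a_1$ singular. This realizes (Z0) with $\kappa=1$, and we
take $z=z_1$.

\smallskip
\emph{From level $t$ to level $t+1$.} Now $\diam\gamma(J)=\rho_{t+1}$ and
$R\ge\rho_{t+1}^3$. Put $e=e_t$ and $\eta=\rho_t^{1/(10n)}$. By the choice of
$G$,
\begin{equation}\label{EqEta}
\lambda\le\rho_t\le\eta=\rho_{t+1}^{\,30\cdot2^T}\le R^{\,10\cdot2^T}.
\end{equation}

\smallskip
\emph{Step 1. Two occurrences of the same pattern.} The set $\gamma(J_*)$ is
connected and has diameter $R$. So it contains $\lfloor\mu^{-1/10}/3\rfloor$
points at mutual distances at least $3R\mu^{1/10}$. Each of them lies on a piece
of $\gamma|_{J_*}$ of diameter $\rho_t$, to which the induction hypothesis
applies.

By \eqref{EqK}, the number of patterns of level $t$ with a $K$-rational chain is
$O(\mu^{-1/20})$. Hence two of the pieces give the same pattern $Z'$, on the same
subspace $\La'$. By (R1) we have $\La'\subset\La$. Let $(z_1,\varphi_1)$ and
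$(z_2,\varphi_2)$ be the corresponding data. By \eqref{EqEta} and (R3),
\begin{equation}\label{EqEll}
R^2\le R\mu^{1/10}\le\ell\le R .
\end{equation}

Let $V$ be the orthogonal complement of $\La'$ in $\La$. Put $d=\dim V$ and
$w_i=\pi_Vz_i$. As a function on $\La'$, the restriction of $g$ to $\La'+w_1$ is
$Q_{z_1,\La'}$. By (R3), its restriction to $\La'+w_2$ differs from
$Q_{z_2,\La'}$ by a polynomial of norm $O(\lambda)$, which we absorb into
$\varphi_2$.

We now have $\|\varphi_i\|\lesssim\eta$, and the jets of $g+\varphi_i$ on a set
$X_i\subset\La'+w_i$ form a copy of $Z'$ at height $w_i$. The set $X_i$ has
$p\le2^{T-1}$ points, all within $2\rho_t$ of $a_i$. Let $\xi_i$ be its first
point. The sets $X_1$ and $X_2$ are disjoint, and both lie within $2\rho_{t+1}$
of $a_1$. In all cases below we take $z=z_1$.

\smallskip
\emph{Step 2. One perturbation for both copies.} Lemma \ref{LmInterp}(2) gives a
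polynomial $q$ that equals $0$ to second order on $X_1$ and $1$ to second order
on $X_2$, with
$$\|q\|\lesssim\ell^{-6p}\le R^{-6\cdot2^T}.$$
Apply Lemma \ref{LmInterp}(1) to $\varphi_1+q(\varphi_2-\varphi_1)$. We get a
polynomial $\varphi'$ on $\La$, of degree at most $D$, with the same jets as
$\varphi_i$ on $X_i$ for $i=1,2$. By \eqref{EqEta}, $\|\varphi'\|\le R^3$.

So $g+\varphi'$ carries both copies. Let $y_i$ be the $V$-component of its
gradient at $\xi_i$. By \eqref{EqGrad},
$$|y_i|\lesssim R\mu^{9/10}.$$
Adding a function of $w=\pi_Vy$ alone does not change the restrictions of the
jets to $\La'$. It therefore preserves both copies.

\smallskip
\emph{Step 3. The case $d\le3e/4$.} Take $\varphi=\varphi'-y_1\cdot w$. This
anchors the first copy. So $g+\varphi$ realizes (Z1), whose excess is
$2e-d\ge5e/4$.

\smallskip
\emph{Step 4. The case $d>3e/4$ and $|w_2-w_1|\ge R\mu^{1/2}$.} There is a
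symmetric operator $L$ on $V$ with
$$L(w_2-w_1)=y_2-y_1,\qquad
\|L\|\lesssim\frac{|y_2-y_1|}{|w_2-w_1|}\lesssim\mu^{2/5}.$$
Take
$$\varphi=\varphi'-y_1\cdot w-\tfrac12L(w-w_1)\cdot(w-w_1).$$
This anchors both copies. So $g+\varphi$ realizes (Z2), whose excess is $2e$.

\smallskip
\emph{Step 5. The case $d>3e/4$ and $|w_2-w_1|<R\mu^{1/2}$.} Here we discard the
second copy and keep only the direction in which it lies. By \eqref{EqEll},
$$a_2-a_1=\ell v+O(R\mu^{1/2})$$
for a unit vector $v\in\La'$. Dividing the second estimate of \eqref{EqGrad} by
$\ell$, we find
$$|g''(a_1)v|\lesssim\mu^{4/5}+R+\mu^{2/5}\lesssim\mu^{2/5}.$$
Let $S:\La'\to\La'$ and $M:\La'\to V$ be the blocks of the Hessian of
$g+\varphi_1$ at $\xi_1$. This Hessian differs from $g''(a_1)$ by $O(\eta)$, so
$$|Sv|+|Mv|\lesssim\mu^{2/5},\qquad
|\nabla(g+\varphi_1)(\xi_1)|\lesssim R\mu^{9/10}.$$

Let $E$ be the sum of the eigenspaces of $S$ for the eigenvalues of modulus at
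most $\mu^{1/5}$, and put $\kappa=\dim E$. The vector $v_E=\pi_Ev$ satisfies
$|v-v_E|\lesssim\mu^{1/5}$. Hence $\kappa\ge1$, $|v_E|\geq1/2$ and
$|Mv_E|\lesssim\mu^{1/5}$.

Suppose first that $\kappa\le e/2+1$. Let $y_0$ be the $V$-component of
$\nabla(g+\varphi_1)(\xi_1)$, and take
$$\varphi(y)=\varphi_1(y)-(w-w_1)\cdot
\Big(y_0+\frac{v_E\cdot(y-\xi_1)}{|v_E|^2}\,Mv_E\Big).$$
The correction vanishes on $\La'+w_1$, so the first copy and the block $S$ are
unchanged. The copy is now anchored, and the new block $M$ annihilates $v_E$. So
$g+\varphi$ realizes (Z3), whose excess is
$$e+d-\kappa+1\ge e+\tfrac34e-\tfrac12e=\tfrac54e .$$

Suppose now that $\kappa>e/2+1$. We work on $\La'$ instead of $\La$. Add to
$Q_{z_1,\La'}+\varphi_1$ a quadratic polynomial of norm $O(\mu^{1/5})$ that
cancels the gradient at $\pi_{\La'}\xi_1$ and cancels $S$ on $E$. The result
realizes (Z0) on $\La'$, with excess
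$$\frac{\kappa(\kappa+1)}2>\frac{(e+2)(e+4)}8
=\frac54e+\frac{(e-2)^2+4}8>\frac54e .$$

\smallskip
In every case the pattern has level $t+1$, its chain is $K$-rational, and
$\|\varphi\|\lesssim\mu^{1/5}$. The induction is complete.
\end{proof}

\subsection{Proof of Theorem \ref{ThmPath}}
The codimension of $\Sigma$ is given by Lemma \ref{LmCodim}. By
\eqref{EqGeneric} and compactness, the polynomials $j^D_Ih$, $I\in B$, form a
bounded set at a positive distance from $\Sigma$.

Suppose that there is a $(\rho^{-1/N},\rho^A)$-resonant path for $h$ of diameter
at least $\rho$. Restrict it to a piece of diameter $\rho$. Let $I_0$ be a point
of this piece, put $Q=j^D_{I_0}h$, and translate $I_0$ to the origin. Along the
piece, $\nabla Q$ and $\nabla h$ differ by $O(\rho^D)$, which is at most
$\rho^A$. So the piece is $(K,2\rho^A)$-resonant for $Q$. Moreover
$2\rho^A=2\rho_0^6\le\rho_0^5$.

Proposition \ref{PropInduction} with $t=T$ now gives $\La$, $\varphi$ and a point
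$z$ with $|z|\le\rho$, such that the polynomial
$$y\longmapsto Q(z-\pi_\La z+y)+\varphi(\pi_\La y),\qquad y\in\R^n,$$
belongs to $\Sigma_0$. It is within $O(\rho^{1/(10n)})$ of $Q$. For small $\rho$
this is a contradiction.\qed

\section{Steep Hamiltonians}\label{SSteep}

In this section we prove Theorem \ref{ThmSteep}.

\subsection{Two preliminary lemmas}

\begin{lem}\label{LmSteep}
Let $\La$ have dimension $1\leq j\le n-1$. Let $\Gamma\subset B$ be a path in an
affine subspace parallel to $\La$, and let $s>0$ be small.
\begin{enumerate}
\item If $|\pi_\La\omega|\le s$ on $\Gamma$, then
$\diam\Gamma\lesssim s^{1/\alpha_j}$.
\item If $j=1$ and $h$ varies by at most $s$ on $\Gamma$, then
$\diam\Gamma\lesssim s^{1/(\alpha_1+1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Passing to a piece of $\Gamma$, we may assume that $\xi=\diam\Gamma$ is at most a
small fixed constant.

(1) Take $I\in\Gamma$ at distance $\xi$ from another point of $\Gamma$. Since
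$|\omega|$ is bounded below, there is a rotation $O$ with
$\|O-\mathrm{id}\|\lesssim s$ and $O\La\perp\omega(I)$. The path $I+O(\Gamma-I)$
lies in $I+O\La$. It meets every sphere about $I$ of radius at most $\xi$, and
$|\pi_{O\La}\omega|\lesssim s$ on it. Definition \ref{DefSteep} gives
$\xi^{\alpha_j}\lesssim s$.

(2) Now $\Gamma$ is a segment. Fix an integer $m>\alpha_1$, and apply Markov's
inequality to the Taylor polynomial of degree $m$ of $h|_\Gamma$. This gives
$|\pi_\La\omega|\lesssim s/\xi+\xi^m$ on $\Gamma$. We may assume that this bound
is small, since otherwise $\xi\lesssim s$. By (1),
$\xi^{\alpha_1}\lesssim s/\xi+\xi^m$. For small $\xi$ the last term is absorbed
by the left side.
\end{proof}

For a $K$-rational $\La$, let $|\La|$ be the covolume of $\La\cap\Z^n$ in $\La$,
with $|0|=1$. Then $1\le|\La|\le K^{\dim\La}$.

\begin{lem}\label{LmVolume}
Let $\La'$ be $K$-rational, let $k\in\Z^n\setminus\La'$ satisfy $|k|_1\le K$, and
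put $\La=\La'+\R k$. Then $|\La|\le K|\La'|$, and for all $y\in\R^n$
\begin{equation}\label{EqVolume}
|\La|\,|\pi_\La y|\le2K|\La'|\,|\pi_{\La'}y|+|\La'|\,|k\cdot y| .
\end{equation}
\end{lem}

\begin{proof}
Let $u\in\La$ be a unit vector orthogonal to $\La'$. The lattice generated by
$\La'\cap\Z^n$ and $k$ has covolume $|\La'||k\cdot u|$, so
$|\La|\le|\La'||k\cdot u|\le K|\La'|$. We also have
$|k\cdot u||u\cdot y|\le|k\cdot y|+K|\pi_{\La'}y|$ and
$|\pi_\La y|\le|\pi_{\La'}y|+|u\cdot y|$. Together these give \eqref{EqVolume}.
\end{proof}

\subsection{Induction on the multiplicity}
Put
$$\tau_0=\sqrt\eps,\qquad\tau_1=\eps^{1/(\alpha_1+1)},\qquad
\tau_j=\tau_{j-1}^{1/\alpha_j}\quad(2\le j\le n-1).$$
This sequence is nondecreasing, and $\tau_{n-2}=\eps^{na}$, with $a$ as in
Theorem \ref{ThmSteep}. Let $\lambda=\sqrt\eps/c$ and $K=c_1\eps^{-a}$. The
constant $c_1\in(0,1)$ will be chosen at the end, and the implied constants below
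do not depend on it.

For a $K$-rational $\La$ of dimension $j$, put $r(\La)=K^j\tau_j/|\La|$. By Lemma
\ref{LmVolume}, $r$ does not decrease when a vector with $|k|_1\le K$ is added to
$\La$.

\begin{pro}\label{PropSteep}
Let $J$ be as in Proposition \ref{PropOrbit}, and suppose that $\La=\La(J)$ has
dimension $j\le n-1$. Then $\diam I(J)\lesssim r(\La)$. If $j\ge1$, then also
\begin{equation}\label{EqFreq}
|\La|\,|\pi_\La\omega(I(t))|\lesssim K^j\tau_{j-1}\qquad\text{for all }t\in J .
\end{equation}
\end{pro}

\begin{proof}
For $j=0$ this is (R3). Let $j\ge1$, and assume the statement for smaller
dimensions.

Fix $t\in J$ and put $J_s=J\cap[t-s,t+s]$. For a vector $k$ that is resonant
somewhere in $J$, let $s(k)$ be the least $s$ such that $k$ is resonant somewhere
in $J_s$. Put $\La_0=0$. For $i=1,\dots,j$, choose $k_i\notin\La_{i-1}$ with
$s(k_i)$ minimal, and put $\La_i=\La_{i-1}+\R k_i$. Then $\La_j=\La$.

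For $s<s(k_i)$, the space $\La(J_s)$ is one of $\La_0,\dots,\La_{i-1}$. The
induction hypothesis and continuity give
$\diam I(J_{s(k_i)})\lesssim r(\La_{i-1})$. Hence
$$|k_i\cdot\omega(I(t))|\lesssim K\lambda+Kr(\La_{i-1})\lesssim Kr(\La_{i-1}),$$
that is, $|\La_{i-1}||k_i\cdot\omega(I(t))|\lesssim K^i\tau_{i-1}$. Applying
\eqref{EqVolume} for $i=1,\dots,j$, we obtain \eqref{EqFreq}.

Now apply Lemma \ref{LmSteep} to the path $I_J$ of Proposition \ref{PropOrbit}.
If $j=1$, part (2) gives $\diam I(J)\lesssim\tau_1\le r(\La)$. If $j\ge2$, the
number $K^j\tau_{j-1}/|\La|$ lies between $\sqrt\eps$ and
$K^{n-1}\tau_{n-2}\le1/K$. So part (1) gives
\begin{equation}\label{EqDiam}
\diam I(J)\lesssim\big(K^j\tau_{j-1}/|\La|\big)^{1/\alpha_j}\le r(\La),
\end{equation}
where we used $K^j/|\La|\ge1$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmSteep}}
We treat positive times; negative times are similar. Consider the times
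$t\le e^{cK}$ before the action leaves $B_1$.

We claim that $\La([0,t])\ne\R^n$. Otherwise, let $t$ be the first time at which
equality holds. Let $\La^-$ be the span of the vectors resonant at times in
$[0,t)$. It equals $\La([0,t'])$ for $t'<t$ close to $t$, and it is $0$ if $t=0$.
Its dimension $j$ is at most $n-1$. By \eqref{EqFreq} and continuity,
$$|\La^-|\,|\pi_{\La^-}\omega(I(t))|\lesssim K^j\tau_{n-2}.$$
Extend $\La^-$ to $\R^n$ by adding, one at a time, vectors resonant at time $t$.
Each of them satisfies $|k\cdot\omega(I(t))|\le K\lambda\lesssim K\tau_{n-2}$. By
\eqref{EqVolume}, the displayed estimate persists as $j$ increases. For $j=n$ it
reads
$$|\omega(I(t))|\lesssim K^n\tau_{n-2}=c_1^n .$$
Since $\min_B|\omega|>0$, this is impossible once $c_1$ is small. The claim
follows.

Proposition \ref{PropSteep} therefore applies to $[0,t]$. If the dimension of
$\La([0,t])$ is at most $n-2$, the diameter of $I([0,t])$ is
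$O(K^{n-2}\tau_{n-2})=O(K^{-2})$. If the dimension is $n-1$, the first inequality
of \eqref{EqDiam} bounds the diameter by $O(K^{-1/\alpha_{n-1}})$. In both cases
it is $O(\eps^{a/\alpha_{n-1}})$. So the action cannot leave $B_1$ before the
time $e^{cK}=\exp(cc_1\eps^{-a})$, and \eqref{EqNek} follows.\qed

\appendix
\section{Interpolation of jets}\label{AppInterp}

\begin{lem}\label{LmInterp}
Let $\La\subset\R^n$ be a subspace. In \emph{(1)} and \emph{(2)}, all points lie
in the ball of radius $2$ in $\La$, and the constants depend only on $n$.
\begin{enumerate}
\item Let $X$ have at most $2^T$ points, and let $\varphi$ be a polynomial of
degree at most $2D$. Then there is a polynomial $\varphi'$ of degree at most $D$
with the same jets as $\varphi$ on $X$, and with
$\|\varphi'\|\lesssim\|\varphi\|$.
\item Let $0<\ell=|a_2-a_1|\le1$. For $i=1,2$, let $X_i$ consist of $p\le2^T$
points within $\ell/4$ of $a_i$. Then there is a polynomial $q$ of degree less
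than $6p$, with $\|q\|\lesssim\ell^{-6p}$, such that $q$ vanishes on $X_1$ and
$q-1$ vanishes on $X_2$, together with their first and second derivatives.
\item Arbitrary jets at $p\le2^T$ distinct points of $\La$ are attained by a
polynomial of degree at most $D$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Use orthonormal coordinates $y_l$ on $\La$. Divide $\varphi$ successively by
the monic polynomials $\prod_{x\in X}(y_l-x_l)^3$. These have bounded
coefficients, and they vanish on $X$ together with their first and second
derivatives. The remainder $\varphi'$ has the same jets as $\varphi$ on $X$. Its
degree is at most $3n2^T\le D$, and its norm is $O(\|\varphi\|)$.

(2) Put $u(y)=(y-a_1)\cdot(a_2-a_1)/\ell^2$ and
$P_i(u)=\prod_{x\in X_i}(u-u(x))^3$. The roots of $P_1$ lie in $[-1/4,1/4]$ and
those of $P_2$ lie in $[3/4,5/4]$. So their resultant is bounded away from zero.
Hence $A_1P_1+A_2P_2=1$ for polynomials $A_i$ of degree less than $3p$ with
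bounded coefficients. Take $q=(A_1P_1)\circ u$.

(3) Choose a linear function $u$ that separates the points $x_1,\dots,x_p$. The
B\'ezout identity gives polynomials $q_i$ in $u$, of degree less than $3p$, equal
to second order to $1$ at $x_i$ and to $0$ at the other points. Let $\psi_i$ be a
quadratic polynomial with the prescribed jet at $x_i$. Then $\sum_iq_i\psi_i$ has
the required jets, and its degree is at most $3p+1\le D$.
\end{proof}

\end{document}
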